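\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{rema}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{pro}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[Uniqueness for the $L_p$-Minkowski problem]
{Uniqueness and symmetry of solutions to the $L_p$-Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{G93}, Gage showed that the planar logarithmic Minkowski problem with a smooth, positive, even density has only one solution among all convex bodies, symmetric or not. We prove this in every dimension, for every $p\in[0,1)$, and for densities invariant under any orthogonal group with no nonzero fixed vector. More generally, if the $L_p$-Minkowski problem for a measure has a solution with centroid at the origin, then it has no other solution, apart from dilations of direct summands when $p=0$. The proof rests on a sharp inequality of Gage type for two convex bodies. We also obtain the anisotropic version of Firey's conjecture on the limiting shape of the Gauss curvature flow, for group invariant anisotropies.
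\end{abstract}

\maketitle

\section{Introduction}

Minkowski's problem is to recover a convex body $K\subset\R^{n+1}$ from its surface area measure $S_K$. Let $\mathcal K_0$ be the set of convex bodies that contain the origin, possibly on the boundary, and let $h_K$ be the support function of $K$. In the $L_p$ version of the problem \cite{Lut93,CW06} one prescribes the measure
$$dS_{p,K}=h_K^{1-p}\,dS_K,\qquad K\in\mathcal K_0 .$$
For a measure with density $f$ this means solving, in the generalized sense,
\begin{equation}\label{e1.1}
h^{1-p}\det(\nabla^2h+hI)=f\quad\text{on }\Sn .
\end{equation}
The case $p=0$ is the logarithmic Minkowski problem \cite{BLYZ13}. For $p<1$, solutions of \eqref{e1.1} shrink self-similarly under the anisotropic Gauss curvature flow
\begin{equation}\label{e1.2}
\p_th=-\Big(\frac{f}{\det(\nabla^2h+hI)}\Big)^{\alpha},\qquad \alpha=\frac1{1-p},
\end{equation}
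so they are the candidates for its limiting shapes.

A convenient way to solve \eqref{e1.1} is to work with bodies that share the symmetries of $f$. In this way Du, Wang and Zhu \cite{DWZ25} found solutions close to each regular polytope when $p$ is very negative, extending planar results of Andrews \cite{A03}. In that range there are many solutions. We study the range $0\le p<1$, which contains the Gauss curvature flow itself, and ask whether the group-invariant method finds every solution there.

Some condition on $f$ is needed, since uniqueness fails for general data \cite{CLZ17,CLZ19}. For constant $f$ and $p=0$, Firey \cite{Fi74} proved that origin-symmetric solutions are balls, and conjectured that symmetry can be dropped. This was confirmed by Andrews \cite{A99} for $n=2$, and by Brendle, Choi and Daskalopoulos \cite{BCD17} for all $n$ and $-n-1<p<1$. Densities close to a constant are treated in \cite{CFL22,BS24}. Gage \cite{G93} settled the case of smooth even $f$ for $n=1$ and $p=0$.

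A second group of results restricts the competitors instead of the density. Uniqueness among origin-symmetric bodies is tied to the logarithmic Brunn--Minkowski conjecture \cite{BLYZ12}. After progress for $p$ near $1$ \cite{KM22,CHLL20}, that conjecture was proved in \cite{OAI26}. Liu, Sun and Xiong \cite{LSX26} extended it to \emph{centered} bodies, that is, bodies with centroid at the origin, and settled uniqueness within this class. These theorems do not exclude solutions that are not centered. For constant $f$, excluding them is the step from Firey's theorem to his conjecture. This leaves the following question.

\begin{pro}\label{problem}
Let $0\le p<1$, and let $f$ be even, or more generally invariant under a subgroup of $O(n+1)$ with no nonzero fixed vector.\\
(i) Does \eqref{e1.1} have only one solution in the whole class $\mathcal K_0$?\\
(ii) Is this solution the limiting shape of \eqref{e1.2} for every convex initial hypersurface?
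\end{pro}

We answer both questions affirmatively for all $n\ge1$. The exceptional pairs in our results have the form
\begin{equation}\label{e1.3}
K=K_1+\dots+K_m,\qquad L=\lambda_1K_1+\dots+\lambda_mK_m ,
\end{equation}
where $\R^{n+1}=E_1\oplus\dots\oplus E_m$ with $E_j\neq\{0\}$, each $K_j$ is a convex body in $E_j$, and $\lambda_j>0$. If $m\ge2$, then $S_K$ is concentrated on two proper subspaces. Our main theorem requires neither symmetry nor regularity.

\begin{theo}\label{t1.1}
Let $0\le p<1$, let $K\subset\R^{n+1}$ be a centered convex body, and let $L\in\mathcal K_0$ be any body with $S_{p,L}=S_{p,K}$.
\begin{itemize}
\item[(1)] If $p>0$, then $L=K$.
\item[(2)] If $p=0$, then $L$ is centered and \eqref{e1.3} holds with $\prod_j\lambda_j^{\dim E_j}=1$. In particular $L=K$, unless $K$ is a direct sum of lower dimensional bodies.
\end{itemize}
\end{theo}

When $L$ is also assumed to be centered, this is \cite[Theorems 1.3 and 1.5]{LSX26}. The point is that nothing is assumed about $L$. Part (i) of Problem \ref{problem} follows.

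\begin{theo}\label{t1.2}
Let $0\le p<1$, and let $\mathcal S$ be a closed subgroup of $O(n+1)$ with no nonzero fixed vector. Let $f$ be measurable, $\mathcal S$-invariant, and bounded between two positive constants. Then \eqref{e1.1} has exactly one solution $K\in\mathcal K_0$, and this solution is $\mathcal S$-invariant.
\end{theo}

One may take $\mathcal S=\{\pm I\}$, or any group with the spanning property of \cite{DWZ25}. The bound $p\ge0$ is sharp, because for $-n-1<p<0$ uniqueness already fails among origin-symmetric bodies \cite{LLL22,M24}.

Both theorems come from the next inequality.

\begin{theo}\label{t1.3}
For centered convex bodies $K,L\subset\R^{n+1}$,
\begin{equation}\label{e1.4}
\frac1{|L|}\int_{\Sn}\frac{h_L^2}{h_K}\,dS_L\le\frac1{|K|}\int_{\Sn}h_L\,dS_K .
\end{equation}
Equality holds if and only if $K$ and $L$ have the form \eqref{e1.3}.
\end{theo}

When $n=1$ and $K$ is the unit disc, \eqref{e1.4} reads $\pi\int_{\p L}h^2ds\le\text{length}\cdot\text{area}$. Gage \cite{G83} proved this for a suitable choice of origin, and treated origin-symmetric planar $K$ in \cite{G93}. His proofs use Bonnesen's inequality, which is special to the plane. We do not use the logarithmic Brunn--Minkowski inequality. In fact \eqref{e1.4} implies its origin-symmetric case (Remark \ref{r5.1}).

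Our last result answers part (ii) of Problem \ref{problem}.

\begin{theo}\label{t1.4}
Let $p$, $f$ and $K$ be as in Theorem \ref{t1.2}, with $f$ smooth. Let $L_t$ solve \eqref{e1.2}, starting from any smooth, uniformly convex body. Translate and dilate $L_t$ so that it is centered and has volume $|K|$. Then the resulting bodies converge to $K$ in the Hausdorff distance as $t$ tends to the extinction time.
\end{theo}

The proof of Theorem \ref{t1.3} has two parts. The first is a sharp trace inequality for one log-concave measure (Theorem \ref{t3.1}). For it we borrow from \cite{OAI26} the idea of estimating matrix fields $\tau B\tau$ by a Bochner-type computation, where $\tau$ is Fathi's Stein kernel \cite{F19}. In \cite{OAI26}, $B$ is the Hessian of a function. Here $B$ is the symmetrized gradient of a vector field that solves a system of linear elasticity, and a different identity is needed. The second part compares two log-concave measures by running Eldan's stochastic localization \cite{E13} on both with one Brownian motion. Couplings of this kind appear in \cite{EM20,KL25}. We control the two processes by the geometric mean of their covariances, and with this choice the trace inequality bounds the resulting drift.

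The plan is as follows. Section 2 collects facts on Stein kernels. The trace inequality is proved in Section 3, and the coupling is constructed in Section 4. In Section 5 we pass to convex bodies and prove Theorem \ref{t1.3}. Theorems \ref{t1.1} and \ref{t1.2} are proved in Section 6, and Theorem \ref{t1.4} in Section 7.

\section{Log-concave measures and Stein kernels}

\subsection{Notations}
We put $d=n+1$ and sum over repeated indices. Volume is denoted by $|\cdot|$, spherical Lebesgue measure by $\sigma$, and the outer unit normal by $\nn$. We use the following facts from \cite{Sch14}. The measure $S_K$ depends weakly continuously on $K$ and is not concentrated on a closed hemisphere. It satisfies $\int u\,dS_K=0$ and $\int h_K\,dS_K=d|K|$, and
\begin{equation}\label{e2.1}
K=\{x:\ x\cdot u\le h_K(u)\ \text{ for all }u\in\operatorname{supp}S_K\}.
\end{equation}

For a probability measure $\nu$ on $\R^d$ with mean $\bar z$ and a map $g$, we write $\Cov_\nu(g)=\int g(z)(z-\bar z)^\top d\nu$. For $g(z)=z$ this is the covariance matrix of $\nu$.

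\begin{defi}
A smooth function on $\R^d$ is \emph{tame} if each of its derivatives of order at least two is bounded. A probability measure $e^{-V}dz$ is \emph{admissible} if $V$ is tame and $cI\le D^2V\le CI$ for some constants $c,C>0$. A triple $(V_0,V_1,V_2)$ of tame functions is \emph{positive} if
$$\begin{pmatrix}D^2V_0&D^2V_1\\ D^2V_1&D^2V_2\end{pmatrix}\ge0\quad\text{on }\R^d .$$
\end{defi}

If $A_1\le D^2V\le A_2$ for constant positive definite matrices $A_1,A_2$, then the covariance $T$ of $e^{-V}dz$ satisfies
\begin{equation}\label{e2.2}
A_1\le T^{-1}\le A_2 ,
\end{equation}
by the Brascamp--Lieb inequality \cite{BL76} and the Cram\'er--Rao inequality.

\subsection{The Stein kernel of the moment map}
Let $\nu=e^{-V}dz$ be admissible with mean zero. Until the end of Section 3, $\E$ denotes integration against $\nu$. For a matrix field $Q$ set
$$(\delta Q)_i=-\p_jQ_{ij}+Q_{ij}\p_jV,\qquad\text{so that}\qquad \E[(\delta Q)_i\,g]=\E[Q_{ij}\p_jg].$$
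If $Q$ is symmetric, we differentiate $\delta Q$ and integrate by parts against a matrix field $F$ to obtain
\begin{equation}\label{e2.3}
\E\big[\p_k(\delta Q)_i\,F_{ik}\big]=\E\big[\p_kQ_{ij}\,\p_jF_{ik}+\tr(D^2V\,QF)\big],
\end{equation}
provided there is no contribution from infinity.

The kernel in the next lemma is that of \cite{F19}, built from the moment map of \cite{BB13,CEK15}. We include a proof because we need bounds from both sides.

\begin{lemm}\label{l2.1}
There is a smooth convex function $\varphi$ such that $\tau=(D^2\varphi)^{-1}$ satisfies $C^{-1}I\le\tau\le c^{-1}I$ and $\delta\tau=z$. All derivatives of $\tau$ have polynomial growth.
\end{lemm}

\begin{proof}
Caffarelli's theorem \cite{C00} says that the Brenier map from $e^{-W_1}$ to $e^{-W_2}$ is $\sqrt{\beta_1/\beta_2}$-Lipschitz if $D^2W_1\le\beta_1I$ and $D^2W_2\ge\beta_2I$. Let $\mathcal X$ be the set of functions $\phi$ with $\phi(0)=0$, $\nabla\phi(0)=0$ and $C^{-1}I\le D^2\phi\le c^{-1}I$. It is convex, and compact for locally uniform convergence.

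For $\phi\in\mathcal X$, let $\nabla\psi$ be the Brenier map from $e^{-\phi}/\int e^{-\phi}$ to $\nu$. Caffarelli's theorem, applied to this map and its inverse, gives $C^{-1}I\le D^2\psi\le c^{-1}I$. Let $a$ be the minimum point of $\psi$. Then $\phi\mapsto\psi(\cdot+a)-\psi(a)$ maps $\mathcal X$ to itself. Since $\int\nabla\psi\,e^{-\phi}=0$, the points $a$ stay bounded, so this map is continuous by the uniqueness of Brenier maps. By the Schauder--Tychonoff theorem it has a fixed point $\phi$. For this $\phi$,
$$\int\big(\nabla\phi(y)-\nabla\phi(y-a)\big)\cdot a\ e^{-\phi(y)}dy=0,$$
which forces $a=0$. Thus $\nabla\phi$ pushes $e^{-\phi}/\int e^{-\phi}$ to $\nu$, and
$$\log\det D^2\phi=V(\nabla\phi)-\phi+\text{const}.$$
The right side is bounded, because the left side is, and its gradient is $O(1+|y|)$. We apply the interior $C^{2,\alpha}$ estimate \cite{C90} and then Schauder estimates on balls of radius $(1+|y|)^{-1}$. They show that $\phi$ is smooth, with derivatives of polynomial growth.

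Let $\varphi$ be the Legendre transform of $\phi$, so that $\tau(\nabla\phi)=D^2\phi$. The identity
$\int\p_i\phi\;g(\nabla\phi)e^{-\phi}=\int\p_{ij}\phi\;(\p_jg)(\nabla\phi)e^{-\phi}$
then says that $\delta\tau=z$.
\end{proof}

\section{A sharp trace inequality}

\begin{theo}\label{t3.1}
Let $\nu=e^{-V_0}dz$ be admissible with covariance $T$, let $(V_0,V_1,V_2)$ be a positive triple, and put $\Gamma_k=\Cov_\nu(\nabla V_k)$. If $\Lambda$ is a matrix such that $\Lambda T$ is symmetric, then
\begin{equation}\label{e3.1}
\tr\Lambda^2-2\tr(\Gamma_1\Lambda^\top)+\tr\Gamma_2\ \ge\ \frac1d\,(\tr\Lambda-\tr\Gamma_1)^2 .
\end{equation}
\end{theo}

After a translation we may assume that $\nu$ has mean zero. We write $V=V_0$ and take $\varphi$ and $\tau$ from Lemma \ref{l2.1}. Call a smooth field \emph{regular} if the field and each of its derivatives, multiplied by any polynomial, lie in $L^2(\nu)$. Integration by parts in a product of two regular fields gives no contribution from infinity. Theorem \ref{t3.1} will follow from the next lemma.

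\begin{lemm}\label{l3.1}
There is a regular symmetric matrix field $Q$ such that
$$\delta Q=\Lambda z\qquad\text{and}\qquad \E\tr(D^2V\,Q\tau^{-1}Q)\le\tr\Lambda^2 .$$
\end{lemm}

We obtain $Q$ as the stress of an elastic medium under the load $\Lambda z$. The symmetry of $\Lambda T$ says that this load has no torque. For a vector field $\xi$ write $B(\xi)_{ij}=\frac12(\p_j\xi_i+\p_i\xi_j)$.

\begin{lemm}\label{l3.2}
There is a regular vector field $\xi$ with $\delta\big(\tau B(\xi)\tau\big)=\Lambda z$.
\end{lemm}

\begin{proof}
Let $\mathcal E(\eta)=\E\tr\big(B(\eta)\tau B(\eta)\tau\big)$, which is comparable to $\E|B(\eta)|^2$. For $\eta\in C_c^\infty$, integration by parts gives
\begin{align*}
2\E|B(\eta)|^2&=\E\big[|\nabla\eta|^2+(\operatorname{div}\eta-\nabla V\cdot\eta)^2-D^2V\eta\cdot\eta\big],\\
\E\big[(z\cdot\nabla V)|\eta|^2\big]&=\E\big[d\,|\eta|^2+2\eta_iz_j\p_j\eta_i\big].
\end{align*}
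Since $D^2V\le CI$ and $z\cdot\nabla V\ge\frac c2|z|^2-\text{const}$, we get
\begin{equation}\label{e3.2}
\E\big[|\nabla\eta|^2+|z|^2|\eta|^2\big]\le C'\big(\mathcal E(\eta)+\E|\eta|^2\big).
\end{equation}
By density this holds on $H^1(\nu)$. Hence $H^1(\nu)$ embeds compactly in $L^2(\nu)$, and the Fredholm alternative applies to $\mathcal E$. The kernel of $\mathcal E$ consists of the fields $a+\Omega z$ with $\Omega$ antisymmetric. For such a field,
$$\E[\Lambda z\cdot(a+\Omega z)]=\tr(\Omega^\top\Lambda T)=0 .$$
So there is a weak solution $\xi\in H^1(\nu)$. The system satisfies the Legendre--Hadamard condition uniformly, and therefore $\xi$ is smooth.

Testing the equation with $\chi^2\xi$, where $\chi\in C_c^\infty$, gives
$$\mathcal E(\chi\xi)\le\E\big[\chi^2\Lambda z\cdot\xi+c^{-2}|\nabla\chi|^2|\xi|^2\big].$$
Take for $\chi$ cutoffs of $\omega^k$, where $\omega=(1+|z|^2)^{1/2}$, and use \eqref{e3.2}. We find that if $\omega^k\xi\in L^2(\nu)$, then $\omega^k\nabla\xi$ and $\omega^{k+1}\xi$ lie in $L^2(\nu)$. By induction this holds for all $k$. For higher derivatives we use the interior $L^2$ estimates on balls of radius $\omega^{-l}$, with $l$ large in terms of the order. On each such ball $e^{-V}$ is comparable to a constant, and the rescaled coefficients have bounded derivatives up to that order, by Lemma \ref{l2.1}. Summing over a covering with bounded overlap shows that $\xi$ is regular.
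\end{proof}

\begin{proof}[Proof of Lemma \ref{l3.1}]
Take $\xi$ from Lemma \ref{l3.2} and define
$$P_{ij}=\p_j\xi_i,\quad B=B(\xi),\quad Q=\tau B\tau,\quad M=B\tau=\tau^{-1}Q,\quad N=P\tau .$$

\emph{Step 1. An integral identity.}
Apply \eqref{e2.3} to $Q$ with $F=M+N$, apply it to $\tau$ with $F=MN$, and subtract. In both cases the integrands are products of two regular fields. Since $\tau MN=QN$, we obtain
\begin{equation}\label{e3.3}
\E\big[\Lambda_{ik}M_{ik}+\Lambda_{ik}N_{ik}-\tr(MN)\big]=\E\tr(D^2V\,Q\tau^{-1}Q)+\E J,
\end{equation}
where
$$J=\p_kQ_{ij}\,\p_j(M+N)_{ik}-\p_k\tau_{ij}\,\p_j(MN)_{ik}.$$
The equations $\delta\tau=z$ and $\delta Q=\Lambda z$ give
$$\E[\Lambda_{ik}N_{ik}]=\E[\Lambda z\cdot\xi]=\E[Q_{ij}\p_j\xi_i]=\E\tr(MN).$$
Put $y=\nabla\varphi(z)$, so that $\p_jy_i=(\tau^{-1})_{ij}$. The same two equations give $\E[yz^\top]=I$ and
$$\E M_{ik}=\E[Q_{kj}\p_jy_i]=\E[(\Lambda z)_k\,y_i]=\Lambda_{ki}.$$
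So the left side of \eqref{e3.3} equals $\tr\Lambda^2$.

\emph{Step 2. $J\ge0$ at every point.}
Under a linear change of variables $\tau$ and $Q$ are contravariant, $\xi$ is covariant, and $J$ is a scalar. We may therefore assume that $\tau=I$ at the given point. There $C_{ijk}:=\p_k\tau_{ij}=-\p_{ijk}\varphi$ is totally symmetric. From $Q_{ji}=\tau_{ja}M_{ai}$ we get $\p_kQ_{ij}-C_{ajk}M_{ai}=\p_kM_{ji}$. Hence
$$J=\p_kQ_{ij}\,\p_jM_{ik}+\p_kM_{ji}\,\p_jN_{ik}-C_{ajk}\,\p_jM_{ai}\,P_{ik}.$$
Now $\p_jN_{ik}=\p_{jk}\xi_i+P_{ia}C_{ajk}$. The two terms containing $P$ cancel, by the symmetry of $C_{ijk}$. Renaming the indices in the first term, we are left with
$$J=\p_kM_{ji}\,\big(\p_iQ_{jk}+\p_{jk}\xi_i\big).$$
At our point,
\begin{align*}
\p_{jk}\xi_i&=\p_kB_{ij}+\p_jB_{ik}-\p_iB_{jk},\\
\p_iQ_{jk}&=\p_iB_{jk}+B_{ja}C_{aik}+B_{ka}C_{aij},\\
\p_kM_{ji}&=\p_kB_{ij}+B_{ja}C_{aik}.
\end{align*}
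Thus $\p_iQ_{jk}+\p_{jk}\xi_i=\p_kM_{ji}+\p_jM_{ki}$, and
$$J=\frac12\sum_{i,j,k}\big(\p_kM_{ji}+\p_jM_{ki}\big)^2\ge0 .$$
Together with \eqref{e3.3}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.1}]
Evaluate the block Hessian of the triple on the vectors $(Q\tau^{-1/2}e_l,-\tau^{1/2}e_l)$, where $e_l$ is the standard basis, and sum over $l$. This gives
$$\tr(D^2V_0\,Q\tau^{-1}Q)-2\tr(D^2V_1\,Q)+\tr(D^2V_2\,\tau)\ge0 .$$
We have $\E\tr(D^2V_1\,Q)=\E[\Lambda z\cdot\nabla V_1]=\tr(\Gamma_1\Lambda^\top)$ and $\E\tr(D^2V_2\,\tau)=\tr\Gamma_2$. So the left side of \eqref{e3.1} is nonnegative by Lemma \ref{l3.1}. Applying this conclusion to $\Lambda-sI$ with $s=(\tr\Lambda-\tr\Gamma_1)/d$ yields \eqref{e3.1}.
\end{proof}

\section{A coupling of two log-concave measures}

For positive definite matrices $S,T$, let $A=(T^{1/2}S^{-1}T^{1/2})^{1/2}$ and define
$$\Lambda=\Lambda(S,T)=T^{1/2}AT^{-1/2},\qquad G_k=T^{-1/2}A^{k+1}T^{-1/2}\quad(0\le k\le3).$$
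These matrices depend smoothly on $(S,T)$. The matrix $\Lambda$ is diagonalizable with positive eigenvalues, $\Lambda T$ is symmetric, and
\begin{equation}\label{e4.1}
\Lambda^2=TS^{-1},\quad G_0T=\Lambda^\top,\quad G_1=S^{-1},\quad G_{k+1}=G_k\Lambda=\Lambda^\top G_k .
\end{equation}
Each $G_k$ is positive definite, and
\begin{equation}\label{e4.2}
\begin{pmatrix}G_k&G_{k+1}\\G_{k+1}&G_{k+2}\end{pmatrix}\ge0,\qquad k=0,1 .
\end{equation}

\begin{theo}\label{t4.1}
Let $\mu=e^{-U}dx$ and $\nu=e^{-V_0}dz$ be admissible, with means $x_0,z_0$ and covariances $S_0,T_0$. Let $(V_0,V_1,V_2)$ be a positive triple. There are random vectors $X\sim\mu$ and $Z\sim\nu$ on one probability space for which
$$\mathcal D:=\E\big[(Z-z_0)\cdot\nabla U(X)+(X-x_0)\cdot\nabla V_2(Z)-2(Z-z_0)\cdot\nabla V_1(Z)\big]$$
has the following properties.
\begin{itemize}
\item[(1)] $\mathcal D\ge0$.
\item[(2)] For all $R,\eta>0$ there is $\gamma=\gamma(d,R,\eta)>0$ such that the following holds. Suppose that $\mathcal D\le\gamma$ and
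\begin{equation}\label{e4.3}
\int e^{2|x|}d\mu+\int(1+|\nabla V_1|)e^{2|z|}d\nu\le R,\qquad S_0,T_0\ge R^{-1}I .
\end{equation}
Then $\Lambda_0=\Lambda(S_0,T_0)$ satisfies $|\tr\Lambda_0-\tr\Cov_\nu(\nabla V_1)|\le\eta$, and
$$\big|\E g(Z-z_0)-\E g(\Lambda_0(X-x_0))\big|\le\eta$$
for every $1$-Lipschitz function $g$.
\end{itemize}
\end{theo}

\begin{proof}
Fix $c,C>0$ such that $cI\le D^2U\le CI$ and $cI\le D^2V_0\le CI$.

\emph{Step 1. The process.}
Consider the probability measures
$$\mu_t\propto e^{a\cdot x-\frac12B_2x\cdot x}\mu,\qquad \nu_t\propto e^{b\cdot z-\frac12B_0z\cdot z}\nu,$$
with means $x_t,z_t$ and covariances $S_t,T_t$. Form $\Lambda=\Lambda_t$ and $G_k=G_k(t)$ from $(S_t,T_t)$. The vectors $a,b$ and the symmetric matrices $B_0,\dots,B_3$ start at zero and solve
\begin{equation}\label{e4.4}
\begin{gathered}
da=G_2x_t\,dt+\Lambda^\top G_0^{1/2}dw,\qquad db=G_0z_t\,dt+G_0^{1/2}dw,\\
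dB_k=G_k\,dt,
\end{gathered}
\end{equation}
where $w$ is a Brownian motion in $\R^d$ with filtration $\mathcal F_t$. The coefficients are smooth functions of $(a,b,B_0,B_2)$, so there is a local solution. By \eqref{e2.2},
\begin{equation}\label{e4.5}
B_2+cI\le S_t^{-1}\le B_2+CI,\qquad B_0+cI\le T_t^{-1}\le B_0+CI .
\end{equation}

Fix $\kappa>\sqrt{C/c}$. We claim that the eigenvalues of $\Lambda_t$ stay in $(\kappa^{-1},\kappa)$. This holds at $t=0$. If it holds before time $t$, then $\kappa^{-2}B_0\le B_2\le\kappa^2B_0$ at time $t$. Then \eqref{e4.5} gives the strict inequalities $\kappa^{-2}T_t^{-1}<S_t^{-1}<\kappa^2T_t^{-1}$, and the claim follows by continuity. Consequently
$$\kappa^{-1}(B_0+cI)\le G_0\le\kappa(B_0+CI),\qquad \kappa^{-k}B_0\le B_k\le\kappa^kB_0 .$$
So on bounded time intervals all $B_k$ and $G_k$ are bounded by deterministic constants. The means $x_t,z_t$ grow at most linearly in $a,b$, because their derivatives in these variables are $S_t,T_t$. Hence the solution exists for all time. Moreover,
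\begin{equation}\label{e4.6}
B_0(t),\,B_2(t)\ge c\kappa^{-3}t\,I ,
\end{equation}
so $S_t$ and $T_t$ tend to zero at a deterministic rate.

As in \cite{E13}, It\^o's formula for the densities gives
$$d\mu_t(x)=(x-x_t)\cdot\Lambda^\top G_0^{1/2}dw\ \mu_t(x),\qquad d\nu_t(z)=(z-z_t)\cdot G_0^{1/2}dw\ \nu_t(z).$$
Write $\mu_t[g]$ and $\nu_t[g]$ for the integrals of a map $g$. If $g$ is Lipschitz, these are square integrable martingales, with
\begin{equation}\label{e4.7}
d\mu_t[g]=\Cov_{\mu_t}(g)\Lambda^\top G_0^{1/2}dw,\qquad d\nu_t[g]=\Cov_{\nu_t}(g)G_0^{1/2}dw .
\end{equation}
The second moments $S_t+x_tx_t^\top$ and $T_t+z_tz_t^\top$ are martingales as well. Thus $x_t$ and $z_t$ converge in $L^2$, and we call the limits $X$ and $Z$. Since $S_t,T_t\to0$, we have
$$\mu_t[g]=\E[g(X)|\mathcal F_t],\qquad \nu_t[g]=\E[g(Z)|\mathcal F_t]$$
for Lipschitz $g$. In particular $X\sim\mu$ and $Z\sim\nu$. By \eqref{e4.1} and \eqref{e4.7},
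\begin{equation}\label{e4.8}
dz_t\,dz_t^\top=\Lambda T_t\,dt,\qquad dz_t\,dx_t^\top=T_t\,dt .
\end{equation}

\emph{Step 2. The drift.}
The maps $\nabla U,\nabla V_1,\nabla V_2$ are Lipschitz. So each term of $\mathcal D$ is the expected covariation of two martingales of the form \eqref{e4.7}. Put $\Gamma_k=\Cov_{\nu_t}(\nabla V_k)$. Integration by parts gives $\Cov_{\mu_t}(\nabla U)=I-B_2S$. By \eqref{e4.1}, the three covariations have the densities
\begin{gather*}
\tr\big((I-B_2S)\Lambda^\top G_0T\big)=\tr\Lambda^2-\tr(B_2T),\\
\tr(\Gamma_2G_0\Lambda S)=\tr\Gamma_2,\qquad \tr(\Gamma_1G_0T)=\tr(\Gamma_1\Lambda^\top).
\end{gather*}

Integrating \eqref{e4.2} shows that it also holds with $B_k$ in place of $G_k$. Hence the functions $V_k+\frac12B_kz\cdot z$, $k=0,1,2$, form a positive triple. The first of them is the potential of $\nu_t$ up to an affine function. Theorem \ref{t3.1} for $\nu_t$ gives
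\begin{equation}\label{e4.9}
\begin{split}
\mathcal T_t&:=\tr\Lambda^2-2\tr\big((\Gamma_1+B_1T)\Lambda^\top\big)+\tr(\Gamma_2+B_2T)\\
&\ \ge\frac1d\big(\tr\Lambda-\tr(\Gamma_1+B_1T)\big)^2 .
\end{split}
\end{equation}
Since $T\Lambda^\top=\Lambda T$, we arrive at
\begin{equation}\label{e4.10}
\mathcal D=\lim_{t\to\infty}\E\int_0^t\big(\mathcal T_s+2\tr(B_1\Lambda T)-2\tr(B_2T)\big)ds .
\end{equation}

\emph{Step 3. Completing a square.}
Let $\langle v,v'\rangle_s=G_1(s)v\cdot v'$, with norm $|\cdot|_s$. For $s\le t$ put $\zeta_s=z_t-z_s$ and $\theta_s=\Lambda_s(x_t-x_s)$. We insert $B_k=\int G_k$, change the order of integration, and use \eqref{e4.8} and $G_2=G_1\Lambda$. The result is
$$\E\int_0^t\tr(B_1\Lambda T)\,ds=\E\int_0^t|\zeta_s|_s^2\,ds,\qquad \E\int_0^t\tr(B_2T)\,ds=\E\int_0^t\langle\zeta_s,\theta_s\rangle_s\,ds .$$
Next, $\E[\zeta_s\zeta_s^\top|\mathcal F_s]=T_s-\E[T_t|\mathcal F_s]$, and likewise for $x_t-x_s$ with $S$ in place of $T$. Also $\Lambda^\top G_1\Lambda=G_3$ and $\tr(G_1T)=\tr\Lambda^2=\tr(G_3S)$. Therefore
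$$\E\int_0^t\big(|\zeta_s|_s^2-|\theta_s|_s^2\big)ds=\E\,\mathcal R_t,\qquad \mathcal R_t:=\tr\big(B_3(t)S_t\big)-\tr\big(B_1(t)T_t\big).$$
As $2|\zeta|^2-2\langle\zeta,\theta\rangle=|\zeta-\theta|^2+|\zeta|^2-|\theta|^2$, formula \eqref{e4.10} becomes
\begin{equation}\label{e4.11}
\mathcal D=\lim_{t\to\infty}\Big(\E\int_0^t\big(\mathcal T_s+|\zeta_s-\theta_s|_s^2\big)ds+\E\,\mathcal R_t\Big).
\end{equation}

The positivity of the block matrices gives $B_{k+2}\ge B_{k+1}B_k^{-1}B_{k+1}$ for $k=0,1$. Hence
$$\tr(B_3B_2^{-1})\ge\tr(B_2B_1^{-1})\ge\tr(B_1B_0^{-1}).$$
By \eqref{e4.5} and \eqref{e4.6}, $T_t\le B_0^{-1}$ and $S_t\ge(1-O(1/t))B_2^{-1}$. Since $\tr(B_1B_0^{-1})\le\kappa d$, we get $\mathcal R_t\ge-O(1/t)$, with a deterministic constant. Fatou's lemma in \eqref{e4.11} now yields
\begin{equation}\label{e4.12}
\mathcal D\ge\E\int_0^\infty\Big(\mathcal T_s+\big|Z-z_s-\Lambda_s(X-x_s)\big|_s^2\Big)ds .
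\end{equation}
This proves (1).

\emph{Step 4. Proof of (2).}
In this step, $c_R$, $C_R$ and the implied constants depend only on $d$ and $R$. Fix a $1$-Lipschitz function $g$, and let $\Delta$ be the larger of the two quantities to be estimated. For small $\rho>0$, let $t_\rho$ be the first time at which $|a|+|b|+\sum_k\|B_k\|$ reaches $\rho$. For $s\le t_\rho$,
$$\big|e^{b\cdot z-\frac12B_0z\cdot z}-1\big|\le\rho(|z|+|z|^2)e^{|z|},$$
and the same holds for the weight defining $\mu_s$. By \eqref{e4.3}, the quantities $x_s,z_s,S_s,T_s,\Lambda_s,\Gamma_1$ then differ from their initial values by $O(\rho)$. So do the integrals of $1$-Lipschitz functions against $\mu_s$ and $\nu_s$. In particular the coefficients of \eqref{e4.4} are $O(1)$ up to time $t_\rho$, and hence $\E t_\rho\ge\gamma_0(d,R,\rho)>0$.

On the event $\{s<t_\rho\}$ we have $G_1(s)\ge c_RI$. Also
$$\E\big[|Z-z_s-\Lambda_s(X-x_s)|\,\big|\,\mathcal F_s\big]\ge\big|\nu_s[g(\cdot-z_s)]-\mu_s[g(\Lambda_s(\cdot-x_s))]\big| .$$
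Together with \eqref{e4.9}, this shows that on this event the integrand in \eqref{e4.12} has conditional expectation at least $c_R(\Delta-C_R\rho)_+^2$. Thus $\mathcal D\ge c_R\gamma_0(\Delta-C_R\rho)_+^2$. Choose $\rho$ with $C_R\rho\le\eta/2$, and take $\gamma=c_R\gamma_0\eta^2/4$.
\end{proof}

\section{Approximation of convex bodies and proof of Theorem \ref{t1.3}}

For $\eps>0$ let $\psi_\eps(s)=\log(1+e^{s/\eps})$. This function is convex, its derivatives of positive order are bounded, and
\begin{equation}\label{e5.1}
0<\psi_\eps'<1/\eps,\qquad s_+/\eps\le\psi_\eps(s),\qquad |s|\psi_\eps'(s)\le1+\psi_\eps(s).
\end{equation}
For a positive continuous function $h$ on $\Sn$ define
$$\Psi_{\eps,h}(z)=\int_{\Sn}\psi_\eps\big(z\cdot u-h(u)\big)\,d\sigma(u).$$
Given a centered convex body $L$, let $\nu_{\eps,L}$ be the probability measure with density proportional to $\exp(-\Psi_{\eps,h_L}-\frac\eps2|z|^2)$. It is admissible. Write $s_L(z,u)=z\cdot u-h_L(u)$.

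\begin{lemm}\label{l5.1}
Let $Z\sim\nu_{\eps,L}$. As $\eps\to0$, the following hold.
\begin{itemize}
\item[(1)] The density of $Z$ tends to $\mathbf 1_L/|L|$ in $L^1(e^{2|z|}dz)$. Both $\E\Psi_{\eps,h_L}(Z)$ and $\E\int|s_L(Z,u)|\psi_\eps'(s_L(Z,u))\,d\sigma$ tend to zero.
\item[(2)] The measures $\E[\psi'_\eps(s_L(Z,u))]\,d\sigma(u)$ converge weakly to $S_L/|L|$.
\item[(3)] $\E\big[e^{2|Z|}\int\psi_\eps'(s_L(Z,u))\,d\sigma\big]$ stays bounded.
\end{itemize}
\end{lemm}

\begin{proof}
Let $[h]=\{z:z\cdot u\le h(u)\text{ for all }u\}$. Then $\Psi_{\eps,h}\to0$ in the interior of $[h]$, and $\Psi_{\eps,h}\to\infty$ outside $[h]$. By \eqref{e5.1}, there is $c_0>0$ such that $\Psi_{\eps,h}\ge c_0|z|/\eps$ outside a fixed ball. Part (1) follows by dominated convergence, using the last inequality in \eqref{e5.1}.

For $g\in C(\Sn)$ and small $|t|$, set
$$F_\eps(t)=\log\int\exp\big(-\Psi_{\eps,h_L+tg}-\tfrac\eps2|z|^2\big)dz .$$
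The exponent is concave in $(t,z)$, so $F_\eps$ is concave by Pr\'ekopa's theorem. As above, $F_\eps(t)\to\log|[h_L+tg]|$. By Aleksandrov's lemma \cite[Section 7.5]{Sch14}, this limit is differentiable at $t=0$ with derivative $|L|^{-1}\int g\,dS_L$. Concavity forces $F_\eps'(0)=\int g\,\E[\psi_\eps'(s_L)]\,d\sigma$ to converge to this derivative, which is (2).

In (3), the contribution of the fixed ball is bounded by (2). Outside the ball, the integrand times the density is $O(\eps^{-1}e^{2|z|-c_0|z|/\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Denote the left and right sides of \eqref{e1.4} by $\mathcal A$ and $\mathcal B$.

\emph{Step 1. The inequality.}
Let $r=h_L/h_K$. Take $e^{-U}dx=\nu_{\eps,K}$, $e^{-V_0}dz=\nu_{\eps,L}$ and
$$V_k(z)=\int_{\Sn}r(u)^k\,\psi_\eps(s_L(z,u))\,d\sigma(u),\qquad k=1,2 .$$
The triple is positive, since its block Hessian takes the value
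$$\eps|v|^2+\int\psi_\eps''(s_L)\,(v\cdot u+r\,v'\cdot u)^2d\sigma$$
on a vector $(v,v')$. Let $X,Z$ and $\mathcal D=\mathcal D_\eps\ge0$ be given by Theorem \ref{t4.1}. By Lemma \ref{l5.1}, the means $x_0,z_0$ tend to zero, while $\E|\nabla U(X)|$ and $\E|\nabla V_k(Z)|$ stay bounded. So the terms of $\mathcal D_\eps$ that contain $x_0$ or $z_0$ are $o(1)$.

By \eqref{e5.1}, for every real $s$,
$$(Z\cdot u)\,\psi_\eps'(s)\le h_L(u)\psi_\eps'(s)+\psi_\eps(s_L(Z,u)).$$
We take $s=s_K(X,u)$, integrate, and apply Lemma \ref{l5.1} to both bodies:
\begin{align*}
\E[Z\cdot\nabla U(X)]&\le\int h_L\,\E[\psi_\eps'(s_K(X,u))]\,d\sigma+\E\Psi_{\eps,h_L}(Z)+\eps\,\E[Z\cdot X]\\
&=\mathcal B+o(1).
\end{align*}
In the same way,
$$\E[X\cdot\nabla V_2(Z)]\le\int r^2h_K\,\E[\psi_\eps'(s_L(Z,u))]\,d\sigma+o(1)=\mathcal A+o(1).$$
Finally, $Z\cdot u=h_L(u)+s_L(Z,u)$, so Lemma \ref{l5.1} gives
\begin{equation}\label{e5.2}
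\E[Z\cdot\nabla V_1(Z)]=\frac1{|L|}\int rh_L\,dS_L+o(1)=\mathcal A+o(1).
\end{equation}
Altogether $0\le\mathcal D_\eps\le\mathcal B-\mathcal A+o(1)$, which proves \eqref{e1.4}.

\emph{Step 2. Equality implies \eqref{e1.3}.}
If $\mathcal A=\mathcal B$, then $\mathcal D_\eps\to0$. By Lemma \ref{l5.1}, condition \eqref{e4.3} holds with one $R$ for all small $\eps$. Let $\Lambda=\Lambda(S,T)$, where $S$ and $T$ are the covariances of the uniform measures on $K$ and $L$. Part (2) of Theorem \ref{t4.1} shows that $\Lambda$ pushes the first of these measures to the second. Together with \eqref{e5.2}, it also shows that $\tr\Lambda=\mathcal A$. Thus $L=\Lambda K$, and by the divergence theorem
$$\int_{\p K}\big(h_L(\nn)-\Lambda x\cdot\nn\big)\,d\mathcal H^n=|K|(\mathcal B-\tr\Lambda)=0 .$$
The integrand equals $h_K(\Lambda^\top\nn)-x\cdot\Lambda^\top\nn\ge0$. So $\Lambda^\top\nn$ is an outer normal of $K$ at almost every $x\in\p K$. Almost every boundary point has only one normal direction. Hence the support of $S_K$ consists of eigenvectors of $\Lambda^\top$.

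Write $\Lambda=\sum_j\lambda_j\Pi_j$, where the $\Pi_j$ are the spectral projections. Each constraint in \eqref{e2.1} involves only one of the components $\Pi_jx$. Therefore $K=\sum_j\Pi_jK$ and $L=\sum_j\lambda_j\Pi_jK$.

\emph{Step 3. The converse.}
Assume \eqref{e1.3}, and let $\Lambda$ act on $E_j$ as multiplication by $\lambda_j$. At almost every point of $\p K$ or $\p L$ we have $\Lambda^\top\nn=\lambda_j\nn$ for some $j$, and then $h_L(\nn)=\lambda_jh_K(\nn)$. So $h_L=\Lambda x\cdot\nn$ on $\p K$ and $h_L^2/h_K=\Lambda z\cdot\nn$ on $\p L$. The divergence theorem gives $\mathcal A=\tr\Lambda=\mathcal B$.
\end{proof}

\begin{rema}\label{r5.1}
Let $K$ and $L$ be origin-symmetric. Applied to $K+tL$ and $L$, inequality \eqref{e1.4} says that
$$\log|K+tL|-\frac1{|L|}\int h_L\log(h_K+th_L)\,dS_L$$
is nondecreasing in $t\ge0$. Comparing $t=0$ with $t\to\infty$ gives
$$\frac1{|L|}\int h_L\log\frac{h_K}{h_L}\,dS_L\ge\log\frac{|K|}{|L|}.$$
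This is the logarithmic Minkowski inequality. By \cite{BLYZ12} it is equivalent to the main theorem of \cite{OAI26}.
\end{rema}

\section{Uniqueness and proofs of Theorems \ref{t1.1} and \ref{t1.2}}

Fix a centered convex body $K$, and write
$$\langle g\rangle=\frac1{d|K|}\int_{\Sn}g\,h_K\,dS_K ,$$
so that $\langle1\rangle=1$. For any convex body $L$, let $\widehat L$ be its centered translate. Let $\mathcal G(L)\ge1$ be the right side of \eqref{e1.4} divided by the left side, for the pair $K,\widehat L$.

\begin{lemm}\label{l6.1}
Suppose that $dS_K=\varrho\,dS_L$ for a bounded function $\varrho$. Then
\begin{equation}\label{e6.1}
\mathcal G(L)\,\Big\langle\frac{h_L}{h_K}\Big\rangle\le\frac{|L|}{|K|}\,\langle\varrho\rangle .
\end{equation}
If equality holds, then $h_{\widehat L}=\beta\varrho h_K$ $S_L$-almost everywhere, for a constant $\beta>0$.
\end{lemm}

\begin{proof}
Put $\mathcal I=\int h_L\,dS_K=\int h_{\widehat L}\,dS_K>0$. The Cauchy--Schwarz inequality in $L^2(S_L)$ gives
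$$\mathcal I^2\le\int\frac{h_{\widehat L}^2}{h_K}\,dS_L\int\varrho^2h_K\,dS_L=\frac{|L|\,\mathcal I}{|K|\,\mathcal G(L)}\int\varrho\,h_K\,dS_K .$$
This is \eqref{e6.1}. The last assertion is the equality case of the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Let $v=h_L/h_K\ge0$. The hypothesis says that $dS_K=v^{1-p}dS_L$. Hence $|L|/|K|=\langle v^p\rangle$, where $v^0=1$. By Lemma \ref{l6.1} and Jensen's inequality,
$$\langle v\rangle\le\mathcal G(L)\langle v\rangle\le\langle v^p\rangle\langle v^{1-p}\rangle\le\langle v\rangle^p\langle v\rangle^{1-p}=\langle v\rangle .$$
So equality holds throughout. In particular $\mathcal G(L)=1$, and
\begin{equation}\label{e6.2}
h_{\widehat L}=\beta v^{1-p}h_K\qquad S_L\text{-almost everywhere}.
\end{equation}
Since $h_{\widehat L}>0$, we have $v>0$ $S_L$-almost everywhere. Thus $S_K$ and $S_L$ have the same support.

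Let $0<p<1$. Equality in Jensen's inequality shows that $v$ equals a constant $\lambda$ on this support. Then $L=\lambda K$ by \eqref{e2.1}. As $S_{p,\lambda K}=\lambda^{d-p}S_{p,K}$, we get $\lambda=1$.

Let $p=0$. Then \eqref{e6.2} reads $h_{\widehat L}=\beta h_L$, and integration against $S_L$ gives $\beta=1$. So the centroid of $L$ is orthogonal to the support of $S_L$, and must be the origin. Since $\mathcal G(L)=1$, Theorem \ref{t1.3} gives \eqref{e1.3}. The condition on the $\lambda_j$ follows from $|L|=|K|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
We use the existence theorem of \cite{CW06}, in the form of \cite[Theorem 1.7]{BBCY19}. It states that if $-n-1<p<1$, and $f$ is bounded between positive constants and invariant under a closed subgroup of $O(n+1)$, then \eqref{e1.1} has an invariant solution $K\in\mathcal K_0$. The centroid of $K$ is fixed by $\mathcal S$, so $K$ is centered. The measure $dS_K=fh_K^{p-1}d\sigma$ gives no mass to proper subspaces, so $m=1$ in any decomposition \eqref{e1.3}. By Theorem \ref{t1.1}, there is no other solution.
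\end{proof}

\begin{rema}
The same argument applies to measures. For instance, an even measure satisfying the subspace concentration condition is $S_{0,K}$ for an origin-symmetric body $K$ \cite{BLYZ13}. By Theorem \ref{t1.1}, every solution $L\in\mathcal K_0$ of the logarithmic Minkowski problem for such a measure is origin-symmetric.
\end{rema}

\section{The proof of Theorem \ref{t1.4}}

We follow the strategy of Gage \cite{G84} for curve shortening, and show that an isoperimetric ratio decreases to its minimum. By Andrews \cite{A00}, the solution of \eqref{e1.2} stays smooth and uniformly convex, and shrinks to a point in finite time.

We keep the notation of Section 6. Write $dS_K=\varrho\,dS_{L_t}$, so that
$\varrho=fh_K^{p-1}/\det(\nabla^2h+hI)$ with $h=h_{L_t}$. The flow becomes
$$\p_th=-h_K\varrho^\alpha,\qquad\alpha\ge1 .$$
Set $W=\langle h/h_K\rangle$ and $v=|L_t|/|K|$. Minkowski's inequality says that $W^d\ge v$, with equality only if $L_t$ is homothetic to $K$. Along the flow,
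$$\p_tW=-\langle\varrho^\alpha\rangle,\qquad \p_tv=-d\,\langle\varrho^{\alpha-1}\rangle .$$
Since $\alpha\ge1$, Chebyshev's inequality gives $\langle\varrho^\alpha\rangle\ge\langle\varrho\rangle\langle\varrho^{\alpha-1}\rangle$. We use $s=-\log v$, which tends to infinity, as the time variable. By Lemma \ref{l6.1},
\begin{equation}\label{e7.1}
\p_s\log\frac{W^d}{v}=1-\frac{v\,\langle\varrho^\alpha\rangle}{W\langle\varrho^{\alpha-1}\rangle}\le1-\mathcal G(L_t)\le0 .
\end{equation}

Let $\Omega_s=v^{-1/d}\widehat L_t$. By \eqref{e7.1}, $\int h_{\Omega_s}dS_K$ is bounded. As $S_K$ is not concentrated on a closed hemisphere, the bodies $\Omega_s$ lie in a fixed ball. They are centered and have volume $|K|$, so every sequence of them has a subsequence converging to a body with the same two properties.

Since $W^d/v\ge1$, inequality \eqref{e7.1} also shows that $\mathcal G-1$ is integrable in $s$. The functional $\mathcal G$ is continuous and invariant under dilations. So along some sequence $s_j\to\infty$ we have $\Omega_{s_j}\to\Omega$ with $\mathcal G(\Omega)=1$. By Theorem \ref{t1.3}, the pair $K,\Omega$ has the form \eqref{e1.3}. Here $m=1$, because $S_K$ is absolutely continuous, and therefore $\Omega=K$.

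It follows that the monotone quantity $W^d/v$ tends to $1$. Every limit point of $\Omega_s$ then gives equality in Minkowski's inequality, and so coincides with $K$. This proves Theorem \ref{t1.4}.\qed

\begin{thebibliography}{BBCY19}

\bibitem[A99]{A99} B. Andrews, Gauss curvature flow: the fate of the rolling stones, Invent. Math. 138 (1999).

\bibitem[A00]{A00} B. Andrews, Motion of hypersurfaces by Gauss curvature, Pacific J. Math. 195 (2000).

\bibitem[A03]{A03} B. Andrews, Classification of limiting shapes for isotropic curve flows, J. Amer. Math. Soc. 16 (2003).

\bibitem[BB13]{BB13} R. Berman, B. Berndtsson, Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties, Ann. Fac. Sci. Toulouse Math. 22 (2013).

\bibitem[BBCY19]{BBCY19} G. Bianchi, K. J. B\"or\"oczky, A. Colesanti, D. Yang, The $L_p$-Minkowski problem for $-n<p<1$, Adv. Math. 341 (2019); arXiv:1710.04401.

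\bibitem[BLYZ12]{BLYZ12} K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, The log-Brunn--Minkowski inequality, Adv. Math. 231 (2012).

\bibitem[BLYZ13]{BLYZ13} K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, The logarithmic Minkowski problem, J. Amer. Math. Soc. 26 (2013).

\bibitem[BS24]{BS24} K. J. B\"or\"oczky, C. Saroglou, Uniqueness when the $L_p$ curvature is close to be a constant for $p\in[0,1)$, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem[BL76]{BL76} H. J. Brascamp, E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, J. Funct. Anal. 22 (1976).

\bibitem[BCD17]{BCD17} S. Brendle, K. Choi, P. Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, Acta Math. 219 (2017).

\bibitem[C90]{C90} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, Ann. of Math. 131 (1990).

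\bibitem[C00]{C00} L. A. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, Comm. Math. Phys. 214 (2000).

\bibitem[CFL22]{CFL22} S. Chen, Y. Feng, W. Liu, Uniqueness of solutions to the logarithmic Minkowski problem in $\R^3$, Adv. Math. 411 (2022).

\bibitem[CHLL20]{CHLL20} S. Chen, Y. Huang, Q.-R. Li, J. Liu, The $L_p$-Brunn--Minkowski inequality for $p<1$, Adv. Math. 368 (2020).

\bibitem[CLZ17]{CLZ17} S. Chen, Q.-R. Li, G. Zhu, On the $L_p$ Monge--Amp\`ere equation, J. Differential Equations 263 (2017).

\bibitem[CLZ19]{CLZ19} S. Chen, Q.-R. Li, G. Zhu, The logarithmic Minkowski problem for non-symmetric measures, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[CW06]{CW06} K.-S. Chou, X.-J. Wang, The $L_p$-Minkowski problem and the Minkowski problem in centroaffine geometry, Adv. Math. 205 (2006).

\bibitem[CEK15]{CEK15} D. Cordero-Erausquin, B. Klartag, Moment measures, J. Funct. Anal. 268 (2015).

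\bibitem[DWZ25]{DWZ25} S.-Z. Du, X.-J. Wang, B.-C. Zhu, Limiting shape of the $L_p$-Minkowski problem, arXiv:2501.14226.

\bibitem[E13]{E13} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013).

\bibitem[EM20]{EM20} R. Eldan, D. Mikulincer, Stability of the Shannon--Stam inequality via the F\"ollmer process, Probab. Theory Related Fields 177 (2020).

\bibitem[F19]{F19} M. Fathi, Stein kernels and moment maps, Ann. Probab. 47 (2019).

\bibitem[Fi74]{Fi74} W. J. Firey, Shapes of worn stones, Mathematika 21 (1974).

\bibitem[G83]{G83} M. E. Gage, An isoperimetric inequality with applications to curve shortening, Duke Math. J. 50 (1983).

\bibitem[G84]{G84} M. E. Gage, Curve shortening makes convex curves circular, Invent. Math. 76 (1984).

\bibitem[G93]{G93} M. E. Gage, Evolving plane curves by curvature in relative geometries, Duke Math. J. 72 (1993).

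\bibitem[KL25]{KL25} B. Klartag, J. Lehec, Thin-shell bounds via parallel coupling, preprint, 2025.

\bibitem[KM22]{KM22} A. V. Kolesnikov, E. Milman, Local $L^p$-Brunn--Minkowski inequalities for $p<1$, Mem. Amer. Math. Soc. 277 (2022).

\bibitem[LLL22]{LLL22} Q.-R. Li, J. Liu, J. Lu, Nonuniqueness of solutions to the $L_p$ dual Minkowski problem, Int. Math. Res. Not. (2022).

\bibitem[LSX26]{LSX26} Y. Liu, Q. Sun, G. Xiong, The centered logarithmic Brunn--Minkowski inequality, arXiv:2610.10152.

\bibitem[Lut93]{Lut93} E. Lutwak, The Brunn--Minkowski--Firey theory. I. Mixed volumes and the Minkowski problem, J. Differential Geom. 38 (1993).

\bibitem[M24]{M24} E. Milman, A sharp centro-affine isospectral inequality of Szeg\"o--Weinberger type and the $L^p$-Minkowski problem, arXiv:2103.02994.

\bibitem[OAI26]{OAI26} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint, September 23, 2026, \url{https://github.com/openai/math}.

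\bibitem[Sch14]{Sch14} R. Schneider, Convex Bodies: The Brunn--Minkowski Theory, second edition, Cambridge University Press, 2014.

\end{thebibliography}

\end{document}
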